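\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ko}{\mathcal{K}_{os}}
\newcommand{\LE}{\mathrm{G}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Optimal bounds in Koldobsky's discrete slicing problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koldobsky's discrete slicing problem asks for the least number $d_n$ such that every origin-symmetric convex body $K$ whose lattice points span $\R^n$ admits a linear hyperplane $H$ with
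\[
|K\cap\Z^n|\le d_n\,|K\cap H\cap\Z^n|\,\vol(K)^{\frac1n}.
\]
The best bound so far was $O(n^3/\sqrt{\log n})$. We prove that $d_n$ is of order $n$ and that, for all large $n$, the cross-polytope is extremal, so that $d_n=\frac{2n+1}{2n-1}\cdot\frac{(n!)^{1/n}}{2}$. We obtain the optimal order in every codimension, also for bodies with centroid at the origin. Finally, we show that the best constant in the volume-free version of the hyperplane inequality is of order $n$ as well.
\end{abstract}

\maketitle

\section{Introduction}

We write $\K^n$ for the family of convex bodies, i.e., non-empty compact convex sets, in $\R^n$, and $\Ko^n$ for the origin-symmetric ones. An $n$-dimensional body is \emph{centered} if its centroid is the origin, and a plane is \emph{central} if it is a linear subspace. Throughout, $n\ge2$, and the symbols $O(\cdot)$ and $\Omega(\cdot)$ hide absolute constants.

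Bourgain's slicing problem, which was settled by Klartag and Lehec \cite{KLe}, concerns the existence of a hyperplane $H$ with $\vol(K)\le O(1)\vol_{n-1}(K\cap H)\vol(K)^{1/n}$ for $K\in\Ko^n$. If $K$ and its section are measured by an arbitrary even continuous density instead, the right constant has order $\sqrt n$ \cite{Kol,KLi}. In 2013 Koldobsky raised the same question for the lattice point enumerator $\LE(K)=|K\cap\Z^n|$: what is the least $d_n$ such that every $K\in\Ko^n$ with $\dim(K\cap\Z^n)=n$ has a central hyperplane $H$ with
\begin{equation}\label{eq:problem}
\LE(K)\le d_n\,\LE(K\cap H)\vol(K)^{\frac1n}\,?
\end{equation}

Alexander, Henk and Zvavitch \cite{AHZ} proved the analogue of \eqref{eq:problem} for $k$-dimensional sections with the constant $O(1)^n n^{n-k}$, and they observed that the cross-polytope $C_n^\star=\conv\{\pm e_1,\dots,\pm e_n\}$ forces $d_n\ge\Omega(n)$. Regev \cite{Reg} obtained a linear bound for bodies of volume at most $O(1)^{n^2}$. The first polynomial bound for all bodies is due to Freyer and Henk \cite{FH24}, who also suggested that the truth is linear. They showed $d_n\le O(n^2\omega(n)/\log n)$, where $\omega(n)$ is the flatness constant. Their main theorem provides, for centered $K$, a $k$-dimensional central plane $L$ with
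\begin{equation}\label{eq:FH}
\LE(K)^{\frac kn}\le O(\omega(n))^{n-k}\max\Big\{\Big(\frac{n+1}{k+1}\Big)^k,\ \omega(k)\,k\,n\Big\}\,\LE(K\cap L).
\end{equation}
With the recent estimate $\omega(n)\le O(n\sqrt{\log n})$ of Letwin, Reis and Rothvoss \cite{LRR}, this gives $d_n\le O(n^3/\sqrt{\log n})$, and the constant in \eqref{eq:FH} becomes $O(n^4\log n)$ for hyperplanes. Our first result improves both bounds.

\begin{theorem}\label{thm:centered}
Let $K\in\K^n$ be centered and let $k\in\{1,\dots,n-1\}$.
\begin{enumerate}
\item[i)] There is a $k$-dimensional central plane $L$ with
\[
\LE(K)^{\frac kn}\le O(k)^{\min\{k,\,n-k\}}\,\LE(K\cap L).
\]
\item[ii)] If $\dim(K\cap\Z^n)=n$, there is a $k$-dimensional central plane $L$ with
\[
\LE(K)\le O(n)^{n-k}\,\LE(K\cap L)\vol(K)^{\frac{n-k}n}.
\]
\end{enumerate}
\end{theorem}

Since $\vol(C_n^\star)^{1/n}\le 2e/n$, the order of the constant in ii) is optimal for every $k$. In particular, $d_n$ is of order $n$.

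The cross-polytope says nothing about i). For $K\in\Ko^n$ and affine hyperplanes, it was shown in \cite{FH22} that the best constant in i) lies between $\Omega(\sqrt n)$ and $O(n)$. We close this gap, and thereby show that i) is optimal for $k=n-1$.

\begin{theorem}\label{thm:lower}
There is an $n$-dimensional $K\in\Ko^n$ such that every affine hyperplane $A$ satisfies
\[
\LE(K)^{\frac{n-1}n}\ge\Omega(n)\,\LE(K\cap A).
\]
\end{theorem}

In high dimensions we can determine $d_n$ exactly.

\begin{theorem}\label{thm:exact}
There is an $n_0$ such that for all $n\ge n_0$
\[
d_n=\frac{2n+1}{2n-1}\cdot\frac{(n!)^{\frac1n}}2 .
\]
Unless $K$ is a unimodular image of $C_n^\star$, some $H$ satisfies \eqref{eq:problem} with strict inequality.
\end{theorem}

A restriction on $n$ is needed here, because the cube $[-1,1]^n$ gives $d_n\ge3/2$, which exceeds the above value for $n\le4$. We do not try to make $n_0$ explicit. For $1<k<n-1$ we do not determine the optimal constant in Theorem \ref{thm:centered} i).

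Our upper bounds start from Regev's idea \cite{Reg} of choosing the normal vector from a discrete Gaussian distribution (Section \ref{sec:random}). For large bodies we compare lattice points with volume, following \cite{FH24} (Section \ref{sec:centered}). Theorem \ref{thm:exact} requires three further arguments, one of which builds on Barthe's transport proof of the reverse Brascamp--Lieb inequality \cite{Bar} (Section \ref{sec:extremal}). Theorem \ref{thm:lower} is obtained by sampling points of a random lattice according to the measure of Klartag and Livshyts \cite{KLi} (Section \ref{sec:lower}).

\section{Preliminaries}

We collect the tools that are used repeatedly, and refer to \cite{GL} for the classical facts from the Geometry of Numbers. The Euclidean unit ball is $B$, the support function of $K$ is $h(K,\cdot)$, and $K|L$ is the orthogonal projection of $K$ onto $L$. Polar bodies $K^\star$ and polar lattices $\Lambda^\star$ are formed within the linear hull.

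For a centered $K\in\K^n$ we put $Q=\conv(K\cup-K)$ and $K_0=K\cap-K$. By results of Rogers and Shephard \cite{RS} and of Milman and Pajor \cite{MP},
\begin{equation}\label{eq:symm}
\vol(Q)\le2^n\vol(K)\le4^n\vol(K_0).
\end{equation}
Fradelizi \cite{Fra} proved that for a $k$-dimensional central plane $L$ and any translate $A$ of $L$,
\begin{equation}\label{eq:fradelizi}
\vol_k(K\cap A)\le\Big(\frac{n+1}{k+1}\Big)^k\vol_k(K\cap L)\le e^{n-k}\vol_k(K\cap L).
\end{equation}
A linear map makes $K$ \emph{isotropic}, meaning that its uniform distribution has covariance matrix $\Id$. In this position, by \cite{KLS} and \cite{KLe},
\begin{equation}\label{eq:isotropic}
B\subseteq K\subseteq(n+1)B\quad\text{and}\quad\vol(K)^{\frac1n}\ge\Omega(1).
\end{equation}

Now let $Q\in\Ko^n$ be any $n$-dimensional body. Barthe \cite{Bar} showed that if $sB$ is the ellipsoid of minimal volume containing $Q$, then
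\begin{equation}\label{eq:barthe}
\vol(Q)\ge(2s)^n/n!.
\end{equation}
Passing to this position and bounding the determinant by the trace, we obtain for $x_i\in Q$ and $w_i\ge0$
\begin{equation}\label{eq:det}
\det\Big(\sum_iw_ix_ix_i^T\Big)\le\Big(\frac1n\sum_iw_i\Big)^n\Big(\frac{n!\vol(Q)}{2^n}\Big)^2 .
\end{equation}

For an $n$-dimensional lattice $\Lambda$ we normalize the volume by
\[
V(Q,\Lambda)=\frac{n!\vol(Q)}{2^n\det\Lambda},
\]
and analogously within subspaces. If $Q\cap\Lambda$ spans $\R^n$, then $V(Q,\Lambda)\ge1$, with equality only if $Q$ is the convex hull of a lattice basis and its negative. For a subspace $E$ spanned by lattice points, the section--projection inequality of \cite{RS} reads
\begin{equation}\label{eq:secproj}
V(Q\cap E,\Lambda\cap E)\,V(Q|E^\perp,\Lambda|E^\perp)\le V(Q,\Lambda).
\end{equation}

Let $\lambda_i(Q,\Lambda)$ denote the successive minima. Minkowski's second theorem and Kuperberg's bound $\vol(Q)\vol(Q^\star)\ge\pi^n/n!$ \cite{Kup} give
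\begin{equation}\label{eq:minima}
\prod_{i=1}^n\lambda_i(Q^\star,\Lambda^\star)\le2^nV(Q,\Lambda).
\end{equation}
The inequalities of van der Corput and of Henk \cite{Hen} imply
\begin{equation}\label{eq:count}
\frac{V(Q,\Lambda)}{n!}\le|Q\cap\Lambda|\le6^n\prod_{i=1}^n\max\{1,\lambda_i(Q,\Lambda)^{-1}\}.
\end{equation}
We also use Minkowski's bound $\lambda_1(B,\Lambda)\le\sqrt n\,(\det\Lambda)^{1/n}$, and Banaszczyk's theorem \cite{Ban} that the Euclidean covering radius of $\Lambda$ is at most $n/(2\lambda_1(B,\Lambda^\star))$.

Finally, let $\rho(X)=\sum_{x\in X}e^{-\pi|x|^2}$, and let $\theta(s)=\sum_{j\in\Z}e^{-\pi j^2/s^2}$ with $\theta(0)=1$. The function $\theta$ increases from $1$ to $\infty$. Poisson summation yields
\begin{equation}\label{eq:poisson}
\rho(\Lambda^\star)=\det\Lambda\cdot\rho(\Lambda),\qquad\rho(t+\Lambda)\le\rho(\Lambda),\qquad\theta(s)=s\,\theta(1/s).
\end{equation}

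\section{Random slices}\label{sec:random}

For a finitely supported probability measure $\nu$ on $\R^n$, let $\phi(\nu)$ be the maximum of $\nu(H)$ over all central hyperplanes $H$. The following is a sharpened form of Regev's theorem \cite{Reg}.

\begin{proposition}\label{prop:gauss}
Let $Q\in\Ko^n$ and let $\Lambda$ be a lattice such that $Q\cap\Lambda$ spans $\R^n$. Every probability measure $\nu$ on $Q\cap\Lambda$ satisfies
\[
\phi(\nu)\ge\frac{n-1}n\,\big(n\,V(Q,\Lambda)\big)^{-\frac1{n-1}}.
\]
\end{proposition}

We derive it from a lemma that will be needed again in Section \ref{sec:extremal}.

\begin{lemma}\label{lem:gauss}
Let $\nu$ be a finitely supported probability measure on a lattice $\Lambda\subset\R^n$, and let $b_1,\dots,b_n\in\Lambda$ be linearly independent. Then
\[
\phi(\nu)\ge\int\frac{d\nu(x)}{\theta(|x|)}-\frac1{\det\Lambda}\prod_{i=1}^n\frac{|b_i|}{\theta(|b_i|)}.
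\]
\end{lemma}

\begin{proof}
Choose $Y\in\Lambda^\star$ with $\PP(Y=y)=e^{-\pi|y|^2}/\rho(\Lambda^\star)$. Let $x\in\Lambda\setminus\{0\}$. As in \cite{Reg}, \eqref{eq:poisson} shows that the layer $\{y\in\Lambda^\star:x\cdot y=j\}$, $j\in\Z$, has $\rho$-mass at most $e^{-\pi j^2/|x|^2}\rho(\Lambda^\star\cap x^\perp)$. Hence $\PP(x\cdot Y=0)\ge1/\theta(|x|)$, and so
\[
\int\frac{d\nu(x)}{\theta(|x|)}\le\E\,\nu(Y^\perp)\le\phi(\nu)+\frac1{\rho(\Lambda^\star)}.
\]
Next, let $z_1,\dots,z_n$ be independent random integers with $\PP(z_i=l)$ proportional to $e^{-\pi l^2|b_i|^2}$. By Jensen's inequality,
\[
\rho(\Lambda)\ge\prod_{i=1}^n\theta(1/|b_i|)\cdot\E\exp\Big(-\pi\sum_{i\ne j}z_iz_j\,b_i\cdot b_j\Big)\ge\prod_{i=1}^n\theta(1/|b_i|).
\]
(This also follows from the results of \cite{RSD}.) Now apply \eqref{eq:poisson}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
Write $V=V(Q,\Lambda)\ge1$ and define $s>0$ by $\theta(s)^{n-1}=nV$. After a linear map, $sB$ is the minimal ellipsoid of $Q$, and \eqref{eq:barthe} gives $1/\det\Lambda\le V/s^n$. The function $t/\theta(t)=1/\theta(1/t)$ is increasing. So Lemma \ref{lem:gauss}, applied with $b_i\in Q\cap\Lambda$, yields
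\[
\phi(\nu)\ge\frac1{\theta(s)}-\frac V{\theta(s)^n}=\frac{n-1}{n\,\theta(s)}.\qedhere
\]
\end{proof}

\section{Slices of centered bodies}\label{sec:centered}

In this section $K\in\K^n$ is centered, $Q=\conv(K\cup-K)$ and $K_0=K\cap-K$. The exponent in Proposition \ref{prop:gauss} is $\frac1{n-1}$ rather than $\frac1n$, which matters when the volume is huge. For such bodies we pass from affine to central slices in one of two ways. The first always applies, but costs an exponential factor.

\begin{lemma}\label{lem:cover}
For every linear subspace $L\subseteq\R^n$ and every translate $A$ of $L$ we have $\LE(Q\cap A)\le20^n\,\LE(K_0\cap L)$.
\end{lemma}

\begin{proof}
Take a maximal packing of translates of $K_0/4$ with centers in $Q$. By \eqref{eq:symm} it has at most $5^n\vol(Q)/\vol(K_0)\le20^n$ members, and the concentric translates of $K_0/2$ cover $Q$. Two points of $A\cap\Z^n$ in the same translate of $K_0/2$ differ by a point of $K_0\cap L\cap\Z^n$.
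\end{proof}

The second is a variant of an argument from the proof of \cite[Proposition 4.1]{FH24}.

\begin{lemma}\label{lem:wide}
Let $L$ be a $k$-dimensional subspace spanned by lattice points, $1\le k<n$, with $h(Q\cap L,z)\ge2n^3$ for all $z\in\Z^n\setminus L^\perp$. Let $K'=(1+\frac1n)K$. Then every translate $A$ of $L$ satisfies
\[
\LE(K\cap A)\le\frac{\vol_k(K'\cap A)}{\det(\Z^n\cap L)}\le e^{n-k+2}\,\LE(K\cap L).
\]
\end{lemma}

\begin{proof}
Make $K$ isotropic and let $\Lambda$ be the image of $\Z^n$. By \eqref{eq:isotropic}, all non-zero vectors of $(\Lambda\cap L)^\star=\Lambda^\star|L$ have length at least $2n^3/(n+1)\ge n^2$. By Banaszczyk's theorem, the Voronoi cell of $\Lambda\cap L$ in $L$ is therefore contained in $\frac1nB\subseteq\frac1nK_0$. The cells placed at the points of $K\cap A\cap\Lambda$ lie in $K'\cap A$, which is the first inequality. The cells placed at the points of $K\cap L\cap\Lambda$ cover $(1-\frac1n)(K\cap L)$. Together with \eqref{eq:fradelizi} for $K'$ and $(\frac{n+1}{n-1})^k\le e^2$, this gives the second.
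\end{proof}

Both parts of Theorem \ref{thm:centered} rest on the next statement.

\begin{proposition}\label{prop:codim}
Let $W=\lin(K\cap\Z^n)$, $d=\dim W$ and $1\le k<d$. Put $R=V(Q\cap W,\Z^n\cap W)^{1/d}$. There is a $k$-dimensional central plane $L$ with
\[
\LE(K)\le O(1)^{n-k}R^{d-k}\,\LE(K\cap L).
\]
\end{proposition}

\begin{proof}
Let $m=d-k$, $\Lambda=\Z^n\cap W$ and $\lambda_i=\lambda_i((Q\cap W)^\star,\Lambda^\star)$. Since $Q\cap\Lambda$ spans $W$, we have $\lambda_i\ge1$. Set
\[
p_i=\prod_{l=1}^i\frac{\lambda_l}{2R},\qquad0\le i\le d.
\]
The sequence $\log p_i$ is convex, $p_0=1$, and $p_d\le1$ by \eqref{eq:minima}. Hence $p_i\le1$ for all $i$.

We construct subspaces $W=L_0\supset\dots\supset L_{m+1}$ as follows. Choose $y_i\in\Lambda^\star\setminus L_{i-1}^\perp$ minimizing $\ell_i=h(Q\cap L_{i-1},y_i)$, and let $L_i=L_{i-1}\cap y_i^\perp$. Then $\ell_1=\lambda_1$ and $\ell_i\le\lambda_i$. Moreover, $\ell_{i+1}=\min_{t\in\R}h(Q\cap L_{i-1},y_{i+1}-ty_i)$. Rounding $t$ to an integer gives $\ell_i\le\ell_{i+1}+\ell_i/2$, that is, $\ell_{i+1}\ge\ell_i/2$.

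On the points of $Q\cap\Lambda$ in a translate of $L_{i-1}$, the functional $y_i$ takes at most $2\ell_i+1\le3\lambda_i$ values. So some translate $A$ of $L_m$ satisfies
\begin{equation}\label{eq:affine}
\LE(K)\le p_m(6R)^m\,\LE(K\cap A).
\end{equation}
If $k<n/2$ or $p_m\le20^{-n}$, then $20^np_m\le400^{n-k}$, and we are done by Lemma \ref{lem:cover}. So let $k\ge n/2$, whence $m\le d/2$, and let $p_m>20^{-n}$. For $0\le i\le m$, convexity gives $p_m\le p_i^{(d-m)/(d-i)}\le p_i^{1/2}$. Thus
\begin{equation}\label{eq:pi}
p_i\ge400^{-n},\qquad0\le i\le m.
\end{equation}

Suppose first that $R\ge3200^n$. Then $\ell_{m+1}\ge2^{-m}\cdot2Rp_1\ge4^n\ge2n^3$. As $\Lambda^\star=\Z^n|W$, Lemma \ref{lem:wide} applies to $L_m$, and the claim follows from \eqref{eq:affine}.

Now suppose that $R<3200^n$. Let $E\subseteq W$ be spanned by points of $K\cap\Z^n$, with $j=\dim E=d-i>k$. The polars of the projections of $Q\cap W$ and $\Lambda$ along $E$ are sections of $(Q\cap W)^\star$ and $\Lambda^\star$, so their successive minima are at least $\lambda_1,\dots,\lambda_i$. By \eqref{eq:minima}, the projection has normalized volume at least $p_iR^i$. Hence \eqref{eq:secproj} and \eqref{eq:pi} give
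\[
V(Q\cap E,\Z^n\cap E)\le400^nR^j.
\]
We apply Proposition \ref{prop:gauss} in $E$ to the uniform measure on $K\cap E\cap\Z^n$. Since $j-1\ge n/2$, it yields a $(j-1)$-dimensional subspace $E'\subset E$ with
\[
\LE(K\cap E)\le4\,(400^nR)^{\frac1{j-1}}R\,\LE(K\cap E')\le O(R)\,\LE(K\cap E').
\]
Extending $K\cap E'\cap\Z^n$ by further points of $K\cap E\cap\Z^n$ if necessary, we may assume that $E'$ is again spanned by points of $K\cap\Z^n$. Starting from $E=W$, we repeat this step $m$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centered}]
In ii) we have $d=n$, and $R\le n\vol(K)^{1/n}$ by \eqref{eq:symm}. So Proposition \ref{prop:codim} gives the claim.

For i), let first $k>n/2$. If $d\le k$, all lattice points of $K$ lie in one $k$-dimensional central plane. Otherwise, \eqref{eq:count} and Lemma \ref{lem:cover} give $R^d\le d!\,\LE(Q)\le d!\,20^n\LE(K)$, so that $R\le400\,n\,\LE(K)^{1/d}$. By Proposition \ref{prop:codim},
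\[
\LE(K)^{\frac kn}\le\LE(K)^{\frac kd}\le O(n)^{n-k}\,\LE(K\cap L),
\]
and $n<2k$.

Now let $k\le n/2$. Choose linearly independent $v_i\in\lambda_iK_0\cap\Z^n$, where $\lambda_i=\lambda_i(K_0,\Z^n)$, and let $L=\lin\{v_1,\dots,v_k\}$. The body $K$ contains all points $\sum_{i\le k}z_iv_i$ with $|z_i|\le1/(k\lambda_i)$. Hence, by Lemma \ref{lem:cover} and \eqref{eq:count},
\[
\LE(K)^{\frac kn}\le120^k\prod_{i=1}^k\max\{1,\lambda_i^{-1}\}\le(120k)^k\,\LE(K\cap L).\qedhere
\]
\end{proof}

For Theorem \ref{thm:exact} we need a more precise bound for large bodies.

\begin{proposition}\label{prop:large}
Let $n$ be sufficiently large and $R=V(Q,\Z^n)^{1/n}\ge n^{11}$. Then there is a central hyperplane $H$ with $\LE(K)\le R\,\LE(K\cap H)$.
\end{proposition}

\begin{proof}
If there are linearly independent $y_1,y_2\in\Z^n$ with $h(Q,y_i)\le n^5$, then some $(n-2)$-dimensional plane contains at least $\LE(K)/(2n^5+1)^2\ge\LE(K)/R$ lattice points of $K$. This plane lies in a central hyperplane.

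Otherwise, make $K$ isotropic, let $\Lambda$ be the image of $\Z^n$, let $y$ be a shortest non-zero vector of $\Lambda^\star$, and let $H=y^\perp$. By \eqref{eq:isotropic}, every $z\in\Lambda^\star\setminus\R y$ has $|z|\ge n^5/(n+1)$. Subtracting an integer multiple of $y$ from $z$, we may assume that the component of $z$ along $y$ has length at most $|y|/2\le|z|/2$. Then $h(Q\cap H,z)\ge h(B\cap H,z)\ge|z|/2\ge2n^3$, so Lemma \ref{lem:wide} applies to $H$.

The function $F(t)=\vol_{n-1}(K'\cap(H+ty/|y|))$ is unimodal. It is proportional to a probability density of variance at most $4$, so $\int F\le O(\max F)$. Therefore
\[
\sum_{j\in\Z}F(j/|y|)\le\max F+|y|\int F\le O(1+|y|)\max F,
\]
and Lemma \ref{lem:wide} gives $|K\cap\Lambda|\le O(1+|y|)\,|K\cap H\cap\Lambda|$. Finally, Minkowski's bound and \eqref{eq:isotropic} show that $|y|\le\sqrt n\,(\det\Lambda)^{-1/n}\le O(R/\sqrt n)$.
\end{proof}

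\section{The extremal body}\label{sec:extremal}

Throughout this section, $Q\in\Ko^n$ and $\Lambda$ is a lattice such that $S=Q\cap\Lambda$ spans $\R^n$. We write $V=V(Q,\Lambda)=R^n$, and $\nu$ is a probability measure on $S$. For $R\le n^{11}$, Proposition \ref{prop:gauss} gives $\phi(\nu)\ge(1-O(\log n/n))/R$. We remove the error term separately in three ranges of $V$.

For the first two lemmas, choose $n$ points of $S$ whose determinant has maximal absolute value, and map them to $e_1,\dots,e_n$. Then $\Z^n$ has some finite index $\Delta$ in $\Lambda$, and $S\subset[-1,1]^n\cap\frac1\Delta\Z^n$. Moreover, $V=\Delta v$ with $v=n!\vol(Q)/2^n\ge1$. By \eqref{eq:det}, for all $w_x\ge0$,
\begin{equation}\label{eq:det2}
\det\Big(\Id+\sum_{x\in S}w_xxx^T\Big)\le v^2\exp\Big(\sum_{x\in S}w_x\Big).
\end{equation}

\begin{lemma}\label{lem:one}
If $V\le e^{400}$ and $n$ is sufficiently large, then some central hyperplane contains all but two points of $S$.
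\end{lemma}

\begin{proof}
By \eqref{eq:det2}, every $x\in S$ has $|x|^2\le ev^2$, and hence at most $eV^2=O(1)$ non-zero coordinates. The set of non-integral coordinates of $x$ depends only on its class modulo $\Z^n$, and there are $\Delta=O(1)$ classes. So for all but $O(1)$ indices $i$, the $i$th coordinate of every point of $S$ belongs to $\{0,\pm1\}$.

Suppose that the lemma fails. Then for each such $i$ there is a point $e_i+z_i\in S$ with $0\ne z_i\in e_i^\perp$. Join $i$ to $j$ if $z_i\cdot e_j\ne0$. This directed graph has bounded out-degree, so it has an independent set $I$ of size $m\ge\Omega(n)$. The Gram matrix of $(e_i+z_i)_{i\in I}$ is $\Id+Z$, where $Z$ is positive semidefinite and $\tr Z\ge m/\Delta^2$. Giving each of these points the weight $w=m^{-1/2}$ in \eqref{eq:det2}, we find
\[
v^2e^{\sqrt m}\ge\det\big((1+w)\Id+wZ\big)\ge(1+w)^m\frac{w\tr Z}{1+w}\ge e^{\sqrt m-\frac12}\frac{\sqrt m}{2\Delta^2}.
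\]
Thus $\sqrt m\le4V^2$, which is impossible for large $n$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $\delta=e^{-3200}$. If $400\le\log V\le\delta n$, then $\phi(\nu)\ge1/R$.
\end{lemma}

\begin{proof}
Let $\tau=\log V$ and $\Sigma=\int xx^T\,d\nu(x)$. For $y\in\Lambda^\star\setminus\{0\}$ all products $x\cdot y$ with $x\in S$ are integers, so
\begin{equation}\label{eq:miss}
1-\phi(\nu)\le y^T\Sigma y.
\end{equation}
We find a suitable $y$ by the pigeonhole principle.

Let $\sigma_1,\dots,\sigma_n$ be the eigenvalues of $\tau\Sigma$. By \eqref{eq:det2}, $\prod_l(1+\sigma_l)\le e^{3\tau}$, and hence $\sum_l\min\{1,\sigma_l\}\le5\tau$. In particular, $I=\{l:\sigma_l\ge1\}$ has at most $5\tau$ elements. Put $j=\lceil\tau/400\rceil\le\tau/200$, and consider the $2^j\binom nj$ vectors $\xi\in\{0,\pm1\}^n$ with exactly $j$ non-zero entries. The average of $\xi\xi^T$ is $\frac jn\Id$. So, writing $\xi_l$ for the coordinates in an orthonormal eigenbasis of $\Sigma$, at least half of these vectors satisfy
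\[
\sum_{l=1}^n\min\{1,\sigma_l\}\,\xi_l^2\le r^2,\qquad\text{where }r^2=10\tau j/n.
\]
For such $\xi$, the point $(\sqrt{\sigma_l}\,\xi_l)_{l\in I}$ lies in an ellipsoid with semi-axes $r\sqrt{\sigma_l}\ge r$. By the usual packing argument, this ellipsoid is covered by at most $3^{|I|}\prod_{l\in I}\sqrt{\sigma_l}\le e^{7\tau}$ balls of radius $r$. Furthermore, $\Lambda^\star$ has index $\Delta\le e^\tau$ in $\Z^n$. Since
\[
2^{j-1}\binom nj\ge\Big(\frac{200n}\tau\Big)^{\tau/400}>e^{8\tau},
\]
two distinct such vectors $\xi,\xi'$ belong to the same ball and to the same coset of $\Lambda^\star$. For $y=\xi-\xi'$, the indices in $I$ and those outside $I$ each contribute at most $4r^2$ to $\tau\,y^T\Sigma y$. Now \eqref{eq:miss} gives $\phi(\nu)\ge1-80j/n\ge1-\tau/(2n)\ge e^{-\tau/n}$.
\end{proof}

In the remaining range we apply Lemma \ref{lem:gauss} in a position supplied by the Jacobian of Barthe's transport map. We use the following fact \cite{BLYZ}. If $\nu(E)<\dim E/n$ for all subspaces $E$ with $0<\dim E<n$, and $\nu(\{0\})=0$, then after a linear map $\int xx^T|x|^{-2}\,d\nu(x)=\frac1n\Id$.

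\begin{lemma}\label{lem:three}
Let $\delta,a>0$ be fixed. If $n$ is sufficiently large and $V(Q,\Lambda)\le R^n$ for a number $R\in[e^\delta,n^a]$, then $\phi(\nu)>1/R$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction.} We may assume that the support of $\nu$ spans $\R^n$. Among the proper subspaces minimizing $(1-\nu(E))/(n-\dim E)$, choose $E$ of maximal dimension, and put $d=n-\dim E$. Then $E$ is spanned by points of $S$, and comparison with $\{0\}$ gives $1-\nu(E)\le d/n$. If $d<(1-e^{-\delta})n$, then $\phi(\nu)\ge\nu(E)>1/R$. So let $d\ge(1-e^{-\delta})n$.

Condition $\nu$ on the complement of $E$, project it onto $E^\perp$, and call the result $\nu'$. By the choice of $E$, we have $\nu'(F)<\dim F/d$ for all subspaces $F\subset E^\perp$ with $0<\dim F<d$. By \eqref{eq:secproj}, the projection of $Q$ has normalized volume at most $(R^{n/d})^d$. Also $e^\delta\le R^{n/d}\le d^{a'}$, where $a'$ depends only on $a$ and $\delta$. If the lemma holds for $\nu'$, then
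\[
\phi(\nu)\ge1-\frac dn\big(1-\phi(\nu')\big)>1-\frac dn+\frac dnR^{-\frac nd}\ge\frac1R
\]
by the arithmetic-geometric mean inequality.

We may therefore assume that $\nu(\{0\})=0$ and, after a linear map and a dilation, that
\[
\sum_xc_xu_xu_x^T=\Id\quad\text{and}\quad\prod_x|x|^{c_x}=1.
\]
Here $x$ runs through the support of $\nu$, $c_x=n\nu(\{x\})$ and $u_x=x/|x|$. Let $v=n!\vol(Q)/2^n$, so that $1/\det\Lambda\le R^n/v$. By the Cauchy--Binet formula, the numbers $\pi_I=\det(\sqrt{c_x}\,u_x:x\in I)^2$ form a probability distribution on the linearly independent $n$-subsets $I$ of the support, and $\sum_{I\ni x}\pi_I=c_x$.

\emph{Step 2: choice of a position.} Let $T\colon\R\to\R$ be the increasing bijection with $\frac12e^{-|T(r)|}T'(r)=(2\pi)^{-1/2}e^{-r^2/2}$. For $g\in\R^n$ put $t_x=T'(g\cdot u_x)$. The map $\Phi(g)=\sum_xc_xT(g\cdot u_x)\,x$ has the positive definite Jacobian
\[
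M=\sum_xc_xt_x|x|\,u_xu_x^T,
\]
so it is injective. Let $\Gamma=\det M/\prod_xt_x^{c_x}$. Since $\det M=\sum_I\pi_I\prod_{x\in I}t_x|x|$, the arithmetic-geometric mean inequality gives $\Gamma\ge1$. The norm with unit ball $Q$ satisfies $\|\Phi(g)\|_Q\le\sum_xc_x|T(g\cdot u_x)|$. As in \cite{Bar}, we obtain for a standard Gaussian vector $g$
\[
n!\vol(Q)=\int e^{-\|z\|_Q}\,dz\ge\int e^{-\|\Phi(g)\|_Q}\det M\,dg\ge2^n\,\E\,\Gamma.
\]
Hence $v\ge1$, and $\Gamma\le nv$ with probability at least $1-1/n$.

Put $w_x=|x|/t_x$. The mean of $(u_x\cdot u_{x'})^2$ under $\nu\otimes\nu$ is $1/n$, so the pairs with $|u_x\cdot u_{x'}|\le\frac12$ have measure at least $\frac12$. Consider such a pair, say with $|x|\le|x'|$. The function $T'$ is continuous and not constant, and the density of $(g\cdot u_x,g\cdot u_{x'})$ is uniformly bounded below on bounded sets. So there is an absolute constant $\eta>0$ such that $t_x\ge e^\eta t_{x'}$, and hence $w_{x'}\ge e^\eta w_x$, with probability at least $4\eta$. It follows that
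\begin{equation}\label{eq:spread}
(\nu\otimes\nu)\big\{(x,x'):|\log(w_x/w_{x'})|\ge\eta\big\}\ge\eta
\end{equation}
holds with probability at least $\eta$. For large $n$ we can thus fix $g$ such that \eqref{eq:spread} holds and $\Gamma\le nv$.

\emph{Step 3: application of Lemma \ref{lem:gauss}.} Let $\alpha_x=|M^{-1/2}x|$. Then $\int\alpha_x^2/w_x\,d\nu=\frac1n\tr(M^{-1}M)=1$, and so
\[
J:=-\int\log(\alpha_x^2/w_x)\,d\nu\ge0,\qquad\det M\prod_x\alpha_x^{2c_x}=\Gamma e^{-nJ}.
\]
Given $R'>1$, choose $s>0$ with $\int\log\theta(s\alpha_x)\,d\nu=\log R'$. Averaging logarithms with respect to $(\pi_I)$, we find a linearly independent $n$-set $I$ with
\[
\prod_{x\in I}\frac{s\alpha_x}{\theta(s\alpha_x)}\le\Big(\frac s{R'}\Big)^n\prod_x\alpha_x^{c_x}.
\]
We apply Lemma \ref{lem:gauss} to the images of $\Lambda$, $\nu$ and $I$ under $sM^{-1/2}$. Since $\Gamma^{1/2}/v\le\sqrt n$, this gives
\begin{equation}\label{eq:tilt}
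\phi(\nu)\ge\int\frac{d\nu(x)}{\theta(s\alpha_x)}-\sqrt n\,\Big(\frac R{R'}\Big)^ne^{-nJ/2}.
\end{equation}
By Jensen's inequality, the integral is at least $1/R'$.

Suppose now that there are examples with $\phi(\nu)\le1/R$ and $n\to\infty$. If $J\ge4\varepsilon$ infinitely often for some fixed $\varepsilon\in(0,\delta)$, then \eqref{eq:tilt} with $R'=Re^{-\varepsilon}$ gives $\phi(\nu)\ge e^\varepsilon/R-\sqrt n\,e^{-\varepsilon n}$, which contradicts $R\le n^a$. So $J\to0$. Next, \eqref{eq:tilt} with $R'=Re^{1/\sqrt n}$ gives $\int R'/\theta(s\alpha_x)\,d\nu\le1+o(1)$. Hence
\[
\int(e^z-1-z)\,d\nu\to0\quad\text{both for }z=\log\frac{\alpha_x^2}{w_x}\text{ and for }z=\log\frac{R'}{\theta(s\alpha_x)},
\]
and both functions $z$ tend to $0$ in $\nu$-probability. The logarithmic derivative $t\theta'(t)/\theta(t)$ is positive and tends to $1$ as $t\to\infty$, so it is bounded away from $0$ on $\{t:\theta(t)\ge e^{\delta/2}\}$. As $R'\ge e^\delta$, we conclude that $\alpha_x/\alpha_{x'}\to1$ in $\nu\otimes\nu$-probability. Then also $w_x/w_{x'}\to1$, which contradicts \eqref{eq:spread}.
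\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $Q=K$, $\Lambda=\Z^n$, and let $\nu$ be uniform on $K\cap\Z^n$. Then $R=\frac12(n!\vol(K))^{1/n}\ge1$. If $V>e^{400}$, then Lemma \ref{lem:two}, Lemma \ref{lem:three} (with $a=11$) or Proposition \ref{prop:large} yields a central hyperplane $H$ with $\LE(K)\le R\,\LE(K\cap H)$. If $V\le e^{400}$, then Lemma \ref{lem:one} and $\LE(K)\ge2n+1$ yield an $H$ with
\[
\frac{\LE(K)}{\LE(K\cap H)}\le\frac{2n+1}{2n-1}\le\frac{2n+1}{2n-1}\,R.
\]
The last inequality is strict unless $V=1$, that is, unless $K$ is a unimodular image of $C_n^\star$. That body has $2n+1$ lattice points, and at most $2n-1$ of them lie in a central hyperplane.
\end{proof}

\section{Bodies without large slices}\label{sec:lower}

Two further results are needed for Theorem \ref{thm:lower}. The first is the theorem of Klartag and Livshyts \cite[Theorem 1.1]{KLi}, which we state after normalizing the measure and rescaling the body. There are an absolute constant $C_0$, a body $D\in\Ko^n$ with $\vol(D)=6^{-n}$, and a probability density $f_0$ supported on $D$, such that the integral of $f_0$ over every affine hyperplane is at most $C_0/\sqrt n$. In particular, $D$ has width at least $\sqrt n/C_0$ in all directions, so that
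\begin{equation}\label{eq:inball}
\frac{\sqrt n}{2C_0}B\subseteq D.
\end{equation}

The second is the mean value theorem of Siegel and Rogers \cite{Sie,Rog,MR}. Let $\Lambda$ be a Haar-random lattice of determinant $1$, let $1\le j<n$, and let $\Psi\ge0$ be a Borel function on $(\R^n)^j$. The sum of $\Psi$ over the linearly independent $j$-tuples in $\Lambda$ has expectation $\int\Psi$. The sum over the \emph{primitive} $j$-tuples, which are those that extend to a basis of $\Lambda$, has expectation $\int\Psi/(\zeta(n)\cdots\zeta(n-j+1))$.

We fix an absolute constant $\sigma\ge2$ such that $\sum_{j\ge1}(j+2)^ne^{-\pi\sigma^2j^2n/400}\le\frac12$ for all $n$. Let $Y\subset\R^n$ be a set whose points are at mutual distance at least $\sqrt n/10$. It has at most one point of norm less than $\sqrt n/20$, and at most $(j+2)^n$ points of norm less than $(j+1)\sqrt n/20$. Hence
\begin{equation}\label{eq:separated}
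\sum_{y\in Y}e^{-\pi\sigma^2|y|^2}\le\frac32.
\end{equation}
Let $\gamma(x)=\sigma^{-n}e^{-\pi|x|^2/\sigma^2}$ and $f=f_0*\gamma\le\sigma^{-n}$. We call a lattice $\Lambda$ of determinant $1$ \emph{good} if all non-zero vectors of $\Lambda$ and of $\Lambda^\star$ have length at least $\sqrt n/5$. Since $\vol(\frac{\sqrt n}5B)\le(\sqrt{2\pi e}/5)^n$, a random lattice is good with probability $1-o(1)$.

\begin{lemma}\label{lem:good}
If $\Lambda$ is good, then $\sum_{x\in\Lambda}f(x)\ge\frac12$, and $\sum_{x\in\Lambda\cap A}f(x)\le O(1/n)$ for every affine hyperplane $A$.
\end{lemma}

\begin{proof}
By Poisson summation and \eqref{eq:separated}, we have $\sum_{x\in\Lambda}\gamma(x-a)\ge\frac12$ for all $a\in\R^n$. Integrating against $f_0(a)$ gives the first claim.

Let $A=\{x:x\cdot u=b\}$ with $|u|=1$, and let $\psi(x)=e^{-\pi n(x\cdot u-b)^2}$. The function $\gamma(x-a)\psi(x)$ is a Gaussian. Writing $\bar y$ for the projection of $y$ onto $u^\perp$, Poisson summation gives
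\[
\sum_{x\in\Lambda}\gamma(x-a)\psi(x)\le\int\gamma(x-a)\psi(x)\,dx\cdot\sum_{y\in\Lambda^\star}e^{-\pi\sigma^2|\bar y|^2-\pi(y\cdot u)^2/(2n)}.
\]
Split $\Lambda^\star$ into the slabs $j\le10\,y\cdot u/\sqrt n<j+1$, $j\in\Z$. Within a slab, the points $\bar y$ are at mutual distance at least $\sqrt n/10$. By \eqref{eq:separated}, the last sum is therefore at most $3\sum_{j\ge0}e^{-\pi j^2/200}=O(1)$. Integrating against $f_0(a)$, we obtain $\sum_{x\in\Lambda\cap A}f(x)\le O(1)\int f\psi$. The hyperplane integrals of $f$ are at most $C_0/\sqrt n$, so $\int f\psi\le C_0/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We may assume that $n$ is large, and we may replace $\Z^n$ by any lattice. Let $N=n^4$ and $r=\max\{2,\lceil4C_0^2\sigma^2\rceil\}$. Choose $\Lambda$ at random. If it is good, choose independent points $X_1,\dots,X_N\in\Lambda$ with probabilities proportional to $f$. By Lemma \ref{lem:good}, we have $\PP(X_i=x\mid\Lambda)\le2f(x)$. All events below are understood to include the condition that $\Lambda$ is good. Let
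\[
K=\conv\{\pm X_1,\dots,\pm X_N\}.
\]

First we bound the slices. Given $\Lambda$, every hyperplane has probability at most $C_1/n$, for an absolute constant $C_1\ge1$. Let $m=\lceil2eC_1n^3\rceil$, and fix a non-empty set of at most $n$ indices. The probability that $m$ further points $X_i$ fall into the affine hull of the corresponding points is at most $\binom Nm(C_1/n)^m\le2^{-m}$. There are at most $nN^n$ index sets. So with probability $1-o(1)$,
\begin{equation}\label{eq:slices}
\text{every affine hyperplane contains }X_i\text{ for at most }n+m\text{ indices }i.
\end{equation}

Next we show that $K$ is unlikely to contain further lattice points. Fix $q\in\Z^N$ with $\|q\|_1\le r$, let $I$ be its support, and let $X_I=(X_i)_{i\in I}$. Each of the following four events has probability at most $e^{-\Omega(n)}$.

(a) \emph{The tuple $X_I$ is not primitive.} Let $E$ be a subspace of dimension at most $r$. The points of $\Lambda\cap E$ are at mutual distance at least $1$, so $\sum_{x\in\Lambda\cap E}\gamma(x-a)\le O(\sigma^{-n})$ for all $a$. Hence $X_I$ is linearly dependent with probability $O(\sigma^{-n})$. By the mean value theorem, it is independent but not primitive with probability at most $2^r(1-1/(\zeta(n)\cdots\zeta(n-r+1)))=O(2^{-n})$.

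(b) \emph{Some $X_i$ is non-zero and lies outside $D+\sigma\sqrt nB$.} By the mean value theorem, this has probability at most $2N\int_{|x|>\sigma\sqrt n}\gamma$.

(c) \emph{There is a $z\in\Lambda$ such that $(X_I,z)$ is linearly independent and $z-\frac1r\sum_iq_iX_i\in3D$.} By the mean value theorem for $(|I|+1)$-tuples, this has probability at most $2^r\vol(3D)=2^{r-n}$.

(d) \emph{The tuple $X_I$ is linearly independent, and $\sum_{i\in I}t_iX_i\in3D$ for some $t\in\Z^I-q/r$ with $\|t\|_\infty\ge\frac12$.} For fixed $t$, we use the mean value theorem and integrate first over a variable with $|t_i|=\|t\|_\infty$. As $f\le2^{-n}$, the probability is at most $2^r\vol(3D)(2\|t\|_\infty)^{-n}$. The sum over $t$ is $O(2^{-n})$.

There are at most $(2N+1)^r$ vectors $q$, which is polynomial in $n$. So we can fix an outcome for which $\Lambda$ is good, \eqref{eq:slices} holds, and none of (a)--(d) occurs for any $q$. In particular, the points $\pm X_i$ are non-zero and distinct, and $X_i=a_i+g_i$ with $a_i\in D$ and $|g_i|\le\sigma\sqrt n$.

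Let $z=\sum_is_iX_i\in K\cap\Lambda$, where $\|s\|_1\le1$. We use Maurey's empirical method \cite{Pis}. Let $q$ be the sum of $r$ independent random vectors in $\Z^N$, each equal to $\operatorname{sign}(s_i)e_i$ with probability $|s_i|$, and to $0$ with the remaining probability. Then $\E|\sum_i(s_i-q_i/r)g_i|^2\le\sigma^2n/r$. By \eqref{eq:inball} and the choice of $r$, there is thus a $q$ with $\|q\|_1\le r$ and $\sum_i(s_i-q_i/r)g_i\in D$. Since $\sum_i(s_i-q_i/r)a_i\in2D$, we get $z-\frac1r\sum_iq_iX_i\in3D$.

As (a) and (c) do not occur, $z=\sum_{i\in I}p_iX_i$ with integers $p_i$. As (d) does not occur, $|p_i-q_i/r|<\frac12$ for all $i\in I$. Because $\|q/r\|_1\le1$, this forces $z\in\{0,\pm X_1,\dots,\pm X_N\}$.

Hence $|K\cap\Lambda|=2n^4+1$, while $|K\cap A\cap\Lambda|\le1+2(n+m)=O(n^3)$ for every affine hyperplane $A$. In particular, $\dim K=n$. Since $(2n^4+1)^{1/n}=O(1)$, the theorem follows.
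\end{proof}

We close with the asymptotic value of the constant in \eqref{eq:problem} for centered bodies. By \eqref{eq:symm}, we have $R\le(n!\vol(K))^{1/n}$ for $R=V(\conv(K\cup-K),\Z^n)^{1/n}$. So Propositions \ref{prop:gauss} and \ref{prop:large} give \eqref{eq:problem} with the constant $n/e+O(\log n)$. The centered simplex $\conv\{e_1,\dots,e_n,-e_1-\dots-e_n\}$ has volume $(n+1)/n!$ and shows that the leading term cannot be improved. By Theorem \ref{thm:exact}, the corresponding value for symmetric bodies is $n/(2e)+O(\log n)$, so dropping the symmetry costs asymptotically a factor of $2$.

\begin{thebibliography}{99}

\bibitem{AHZ} M. Alexander, M. Henk and A. Zvavitch, A discrete version of Koldobsky's slicing inequality, \emph{Israel J. Math.} 222 (2017).

\bibitem{Ban} W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, \emph{Math. Ann.} 296 (1993).

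\bibitem{Bar} F. Barthe, On a reverse form of the Brascamp--Lieb inequality, \emph{Invent. Math.} 134 (1998).

\bibitem{BLYZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang and G. Zhang, Affine images of isotropic measures, \emph{J. Differential Geom.} 99 (2015).

\bibitem{Fra} M. Fradelizi, Sections of convex bodies through their centroid, \emph{Arch. Math.} 69 (1997).

\bibitem{FH22} A. Freyer and M. Henk, Bounds on the lattice point enumerator via slices and projections, \emph{Discrete Comput. Geom.} 67 (2022).

\bibitem{FH24} A. Freyer and M. Henk, Polynomial bounds in Koldobsky's discrete slicing problem, \emph{Proc. Amer. Math. Soc.} 152 (2024).

\bibitem{GL} P. M. Gruber and C. G. Lekkerkerker, \emph{Geometry of Numbers}, 2nd ed., North-Holland, 1987.

\bibitem{Hen} M. Henk, Successive minima and lattice points, \emph{Rend. Circ. Mat. Palermo (2) Suppl.} 70 (2002).

\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits, Isoperimetric problems for convex bodies and a localization lemma, \emph{Discrete Comput. Geom.} 13 (1995).

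\bibitem{KLe} B. Klartag and J. Lehec, Affirmative resolution of Bourgain's slicing problem using Guan's bound, \emph{Geom. Funct. Anal.} 35 (2025).

\bibitem{KLi} B. Klartag and G. V. Livshyts, The lower bound for Koldobsky's slicing inequality via random rounding, in \emph{Geometric Aspects of Functional Analysis}, Springer, 2020; arXiv:1810.06189.

\bibitem{Kol} A. Koldobsky, A $\sqrt n$ estimate for measures of hyperplane sections of convex bodies, \emph{Adv. Math.} 254 (2014).

\bibitem{Kup} G. Kuperberg, From the Mahler conjecture to Gauss linking integrals, \emph{Geom. Funct. Anal.} 18 (2008).

\bibitem{LRR} B. Letwin, V. Reis and T. Rothvoss, Strongly log-concave measures and lattices, arXiv:2610.29238 (2026).

\bibitem{MR} A. M. Macbeath and C. A. Rogers, Siegel's mean value theorem in the geometry of numbers, \emph{Proc. Cambridge Philos. Soc.} 54 (1958).

\bibitem{MP} V. D. Milman and A. Pajor, Entropy and asymptotic geometry of non-symmetric convex bodies, \emph{Adv. Math.} 152 (2000).

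\bibitem{Pis} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey, \emph{S\'eminaire d'Analyse Fonctionnelle} 1980--1981, Exp.~V.

\bibitem{Reg} O. Regev, A note on Koldobsky's lattice slicing inequality, arXiv:1608.04945 (2016).

\bibitem{RSD} O. Regev and N. Stephens-Davidowitz, An inequality for Gaussians on lattices, \emph{SIAM J. Discrete Math.} 31 (2017).

\bibitem{Rog} C. A. Rogers, Mean values over the space of lattices, \emph{Acta Math.} 94 (1955).

\bibitem{RS} C. A. Rogers and G. C. Shephard, Convex bodies associated with a given convex body, \emph{J. London Math. Soc.} 33 (1958).

\bibitem{Sie} C. L. Siegel, A mean value theorem in geometry of numbers, \emph{Ann. of Math.} 46 (1945).

\end{thebibliography}

\end{document}
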